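\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\setlist[description]{leftmargin=0em,listparindent=\parindent,itemsep=0.5em}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{protocol}{Protocol}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\alg}[1]{\textsf{#1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Adaptively Secure Multi-Party Computation in Large Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a protocol for secure multi-party computation (MPC) in which each of $n$ parties can send far fewer than $n$ bits even though the adversary is \emph{adaptive}. The adversary is malicious and computationally unbounded, and it may corrupt up to $(1/3-\epsilon)n$ parties as the protocol runs. For a circuit with $m$ gates and depth $D$, and any fixed $\delta>0$, each party sends $\Ot(m/n+\sqrt n+Dn^{\delta})$ bits. When $D\le n^{1/2-\delta}$, this is the bound that Dani, King, Movahedi, Saia and Zamani obtained against a static adversary. The protocol is statistically secure and guarantees output delivery. It uses synchronous private channels, and needs no setup, broadcast channel, hardness assumption or memory erasure.

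Our main tool is an adaptively secure protocol for \emph{almost-everywhere MPC}. It has a fixed communication pattern, gives up on only $o(n)$ honest parties, and evaluates circuits of nearly linear size and small depth with $n^{o(1)}$ bits per party.
\end{abstract}

\section{Introduction}
\emph{Secure multi-party computation (MPC)} lets $n$ parties evaluate a function of their private inputs so that a coalition of cheaters learns only its own outputs. When $n$ is large, no party can afford to talk to all the others. Dani, King, Movahedi, Saia and Zamani~\cite{DKM} showed that it does not have to. A circuit with $m$ gates can be evaluated with information-theoretic security while each party sends $\Ot(m/n+\sqrt n)$ field elements.

Their protocol entrusts each gate to a \emph{quorum} of $O(\log n)$ parties. This is safe only if the adversary picks its victims before the quorums are known. An adaptive adversary waits, corrupts one quorum, and reads or rewrites the wire of its choice. Dani et al.\ end their paper by asking what MPC costs against such an adversary.

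The difficulty goes beyond quorums. How can a party hand over its input, if the adversary can afford to corrupt everyone it ever talks to? Random contacts are hard to find at first, but the input has to travel on, and each party along the way remembers where it came from. To our knowledge, all earlier setup-free protocols for general MPC on $n$ inputs that tolerate adaptive corruption of a constant fraction of the parties send $\Omega(n^2)$ bits in total, even for circuits of linear size.

\subsection{Our Contribution}
We show that, for every circuit of depth at most $n^{1/2-\delta}$, adaptive security is possible with the communication of the static protocol, up to polylogarithmic factors. The construction has three parts.

First, we give every gate of a large public circuit its own quorum. An adaptive adversary can capture any quorum it likes, but fewer than $n$ of them altogether. We design the circuit so that reading and rewriting any $n$ of its gates harms only $o(n)$ parties. Privacy comes from a multivariate form of secret sharing that supports multiplication and can be maintained by small local operations.

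Second, we bring inputs and randomness into this shared form without a dealer. Small blocks are merged along a tree, and damaged blocks are voted out using coins stored in the other blocks.

Third, we protect the remaining $o(n)$ parties. Each party deposits shares of its input with hidden proxies. The shares are identified, authenticated and recombined entirely inside the protected circuit, so there is no trail of messages that leads from one share to another.

\subsection{Model}
Parties $P_1,\dots,P_n$ communicate in synchronous rounds over a complete network of private, authenticated channels. As in~\cite{KS}, the adversary observes nothing about a channel between two honest parties, not even whether it is used.

The adversary is malicious, rushing and computationally unbounded. At any moment it may corrupt a party, up to a total of $t$. It then controls that party and learns its entire history, since nothing is erased. Messages that were already sent are delivered. Corrupted parties may send any number of messages. We count the bits that a party sends while it is honest.

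There is no setup phase. The description of our protocol contains two fixed tables, which the adversary knows. Lemmas~\ref{lem:quorum} and~\ref{lem:hash} show that almost every choice of these tables works against all adversaries.

\subsection{Problem Statement}\label{sec:problem}
\begin{description}
\item[Adaptive MPC.]
Party $P_i$ holds $x_i$ and should learn $y_i$, where $(y_1,\dots,y_n)=f(x_1,\dots,x_n)$. Inputs and outputs have $\polylog(n)$ bits. The protocol must emulate the following ideal process. The parties give their inputs to a trusted party. A simulator corrupts the same parties as the real adversary, at the same times, and learns their inputs. It may replace those inputs until it asks for $f$ to be evaluated, which it must do by a fixed round. From then on it also learns the outputs of corrupted parties. Every honest party receives its output.

\item[Almost-Everywhere MPC.]
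A \emph{machine} $T$ works in a constant number of \emph{stages}. Each stage is a randomized Boolean circuit that maps a secret state and one input per party to a new state and one output per party. The \emph{size} of $T$ is its number of gates plus $n$ times the length of the longest input or output. The ideal process runs $T$ stage by stage, as above.

Following Garay and Ostrovsky~\cite{GO}, we allow the protocol to give up on some honest parties. The simulator \emph{seizes} every corrupted party, and it may also seize honest ones. Seizing a party reveals its inputs and outputs so far. It also gives control of the party's inputs not yet used and outputs not yet delivered.
\end{description}

\subsection{Our Results}
Fix constants $\epsilon,\delta>0$. Let $f$ be computed by a Boolean circuit with $m\le\poly(n)$ gates and depth $D$. This covers arithmetic circuits over fields whose elements have $\polylog(n)$ bits.

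\begin{theorem}\label{thm:main}
There is a protocol that solves the adaptive MPC problem with error $n^{-\omega(1)}$, such that:
\begin{itemize}[nosep]
\item It tolerates $t\le(1/3-\epsilon)n$ corruptions.
\item Each honest party sends $\Ot(m/n+\sqrt n+Dn^{\delta})$ bits.
\item It takes $\Ot(Dn^{\delta})$ rounds.
\end{itemize}
With other parameters, each honest party sends $n^{O(1/\log\log n)}(m/n+\sqrt n+D)$ bits, and the protocol takes $\Ot(D)$ rounds.
\end{theorem}

\begin{theorem}\label{thm:ae}
Let $T$ be a machine of size $M\le\poly(n)$ and depth $D$, and let $r$ be an integer with $24\le r\le \log n/(3\log\log n)$. There is a protocol with a fixed communication pattern that solves the almost-everywhere MPC problem for $T$ with error $n^{-\omega(1)}$, such that:
\begin{itemize}[nosep]
\item It tolerates $t\le(1/3-\epsilon)n$ corruptions, and at most $t+o(n)$ parties are seized.
\item Each honest party sends $2^{O(r)}\,\Ot(M/n+Dn^{26/r})$ bits.
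\item It takes $\Ot(Dn^{4/r})$ rounds.
\end{itemize}
\end{theorem}

\begin{description}
\item[Paper Organization.]
Sections~\ref{sec:related} and~\ref{sec:prelim} cover earlier work and the results that we use. Section~\ref{sec:protocol} describes the main protocol, and Section~\ref{sec:proof} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:ae}. Section~\ref{sec:ae} proves Theorem~\ref{thm:ae}, using an encoding procedure that is built in Section~\ref{sec:encode}. Section~\ref{sec:end} lists open problems.
\end{description}

\section{Related Work}\label{sec:related}
Information-theoretic MPC for $t<n/3$ is due to Ben-Or, Goldwasser and Wigderson~\cite{BGW} and to Chaum, Cr\'epeau and Damg{\aa}rd~\cite{CCD}. Much later work lowers the cost per gate. In particular, Damg{\aa}rd, Ishai and Kr{\o}igaard~\cite{DIK} tolerate $(1/3-\epsilon)n$ adaptive corruptions with total work $\Ot(m)+\poly(n,D)$. In these protocols all pairs of parties communicate. Table~\ref{tab} lists the results closest to ours.

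\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
Protocol & Task & Adversary & Also requires & Bits per party\\ \hline
\cite{DIK} & MPC & adaptive & & $\Ot(m/n)+\poly(n,D)$\\
\cite{DKM} & MPC & static & & $\Ot(m/n+\sqrt n)$\\
\cite{BCG} & MPC & static & setup, cryptography & $\Ot(1)$ on average\\
\cite{KS} & agreement & adaptive & erasure & $\Ot(\sqrt n)$\\
Theorem~\ref{thm:main} & MPC & adaptive & & $\Ot(m/n+\sqrt n+Dn^\delta)$\\ \hline
\end{tabular}
\caption{Synchronous protocols that tolerate $(1/3-\epsilon)n$ malicious parties.}\label{tab}
\end{table}

\begin{description}
\item[MPC with Sublinear Overhead.]
The quorum-based protocols of~\cite{DKM,BGT,BCP,BCG} assume static corruptions. Chandran et al.~\cite{CCG} handle adaptive corruptions by hiding the communication graph. They bound the number of contacts of a party rather than its bits, and they use setup, cryptography and erasure. Chandran, Garay, Misra, Ostrovsky and Zikas~\cite{CGM} study the role of erasure in that setting. Blum, Katz, Liu-Zhang and Loss~\cite{BKLL} obtain adaptive security with subquadratic communication from a trusted dealer and cryptography. Garay, Ishai, Ostrovsky and Zikas~\cite{GIOZ} treat the case in which only a few clients have inputs. Almost-everywhere MPC was introduced for sparse networks in~\cite{GO}.

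\item[Byzantine Agreement.]
King and Saia~\cite{KS} reach agreement against an adaptive adversary with $\Ot(\sqrt n)$ bits per party. Their parties erase shares after passing them on. Abraham et al.~\cite{ACD} avoid erasure with a trusted setup and cryptography. We borrow two ideas from~\cite{KS}. One is to defeat flooding with secret labels and a later lottery. The other is to run Rabin's agreement protocol~\cite{Rab} at a node of a tree on coins supplied by its children. For protocols in which a party decides in advance whom to listen to, lower bounds of $\Omega(n^{1/3})$ and $\Omega(\sqrt n)$ per party appear in~\cite{HKK,GK}.

\item[Computing on Encoded Data.]
Replacing parties by many overlapping committees goes back to Bracha~\cite{Bra}. Spielman~\cite{SpiFT} computes on multivariate polynomials one direction at a time. Anshu et al.~\cite{ABG} use tensor products of Reed--Solomon codes to withstand adversarial faults, and Breuckmann, Golowich and Vazirani~\cite{BGV} give a quantum analogue based on subsystem product codes. Our error correction follows this line of work. On top of it we need privacy under adaptive probing, and a way to admit unencoded inputs from parties who may cheat. Packing many values into one element of an extension field is in the spirit of~\cite{CCXY}. Routing packed values through a Bene\v{s} network comes from~\cite{DIK}.
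\end{description}

\section{Preliminaries}\label{sec:prelim}
\begin{description}
\item[Notation.]
We write $[n]=\{1,\dots,n\}$ and assume that $n$ is large. Logarithms are binary, $\Ot$ hides a fixed power of $\log n$, and \emph{negligible} means $n^{-\omega(1)}$. We set $\kappa=2\lceil\log^2n\rceil$.

\item[Simulation.]
We use the framework of~\cite{Can}, with computationally unbounded environments and simulators. The environment chooses the inputs, sees the outputs, and interacts with the adversary throughout. The \emph{error} is the largest statistical distance between its views in the real and ideal processes. Our simulators never rewind. A subprotocol can therefore be replaced by its ideal process, and the errors add.

\item[Classic MPC.]
A group of $h=3h'+1$ parties can evaluate any randomized circuit of size $\poly(h)$ with $\poly(h)$ work in a fixed number $\poly(h)$ of rounds. Security is perfect, with guaranteed output and without erasure, against adaptive corruption of $h'$ malicious parties~\cite{BGW,CDN}; see~\cite{HZ} for the implementation of broadcast. We call this protocol \alg{CMPC}.

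\item[Codes and Circuits.]
Over a field of size $O(q)$, polynomials of degree less than $q$ can be interpolated, evaluated and divided by circuits of size $\Ot(q)$. The same holds for decoding Reed--Solomon codes of length $q$ up to half their distance (see~\cite{SpiFT}). Interpolation and evaluation at fixed points, multiplication by a Toeplitz matrix, sorting~\cite{Bat} and prefix sums all have circuits of quasilinear size and polylogarithmic depth. There are binary linear codes of constant rate that correct a constant fraction of errors and whose encoder and decoder are also such circuits~\cite{SpiLT}.
\end{description}

\section{Our Protocol}\label{sec:protocol}
Each party $P_i$ plays two separate roles. \emph{Client} $i$ holds $x_i$ and wants $y_i$. \emph{Proxy} $i$ takes part in a machine $T$ that is implemented by Theorem~\ref{thm:ae}. The adversary can arrange for any particular proxy to be seized, so a client cannot rely on its own proxy. It must reach $T$ through others, which raises three problems.

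\begin{description}
\item[Privacy.] A client shares its input among a random committee of proxies. The members never contact each other, and they give their shares only to $T$. The adversary therefore cannot find them.
\item[Flooding.] Corrupted clients can send shares to every proxy, and a proxy cannot pass them all to $T$. So each client prepares about $\sqrt n$ committees with different labels, and a later lottery decides which label counts.
\item[Impersonation.] Any seized proxy can claim to hold a share from client $i$. The client cannot name its committee, because the adversary would then corrupt it. Instead, once the claims are committed, the client issues a random linear check in the style of~\cite{RB}. The check travels through a second hidden committee, which is chosen by $T$.
\end{description}

Let $L$ be the power of two with $\sqrt n\le L<2\sqrt n$. A \emph{random label} equals each $a\in[L]$ with probability $\kappa/n$, and is $\bot$ otherwise. Let $\G$ be a field with at least $2^\kappa$ elements, each of $\polylog(n)$ bits, that is large enough to hold an input together with an output. We identify $[n]$ with distinct nonzero elements of $\G$.

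In each step, a client or proxy accepts at most one message from each sender, and $T$ accepts at most one entry per client from each proxy. A \emph{list} is the set of messages that one client or proxy sends in a step, or the set of entries that one proxy gives to or gets from $T$ in a stage. Every list is cut off after $4\kappa L$ items.

\begin{protocol}[Adaptive MPC]\label{pro:main}\leavevmode
\begin{enumerate}
\item \textbf{Deposit.} Client $i$ draws a uniform pad $\rho_i$ as long as its output, and an independent random label $u_{ij}$ for each proxy $j$. Let $U_{ia}=\{j:u_{ij}=a\}$. For each $a\in[L]$, it draws polynomials $s_{ia},s'_{ia}$ over $\G$ of degree at most $\kappa/2$, uniformly subject to $s_{ia}(0)=(x_i,\rho_i)$. It sends each $j\in U_{ia}$ the label $a$ and the \emph{deposit} $(s_{ia}(j),s'_{ia}(j))$.

\item \textbf{Invitation} (stage 1). $T$ draws independent random labels $v_{ij}$ for all $i,j$, and gives proxy $j$ the pairs $(i,v_{ij})$ with $v_{ij}\ne\bot$. For each such pair, proxy $j$ sends $v_{ij}$ to client $i$.

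\item \textbf{Lottery} (stage 2). $T$ draws a $\kappa$-wise independent function $g:[n]\to[L]$ and gives its $O(\kappa\log n)$-bit description to all proxies. Proxy $j$ \emph{keeps} the deposit of client $i$ if its label is $g(i)$, and in that case sends $g$ to client $i$. Client $i$ adopts a function $g'$ that it receives from more than $\kappa/2$ members of $U_{i,g'(i)}$.

\item \textbf{Input Commitment} (stage 3). Each proxy gives $T$ the deposits it kept, with the names of their clients. $T$ stores them.

\item \textbf{Confirmation.} Client $i$ draws $\alpha_i\in\G$ uniformly and forms the polynomial $\beta_i=\alpha_is_{i,g(i)}+s'_{i,g(i)}$. It sends the \emph{check} $(\alpha_i,\beta_i)$ to every proxy $j$ that sent it the label $g(j)$ in Step~2.

\item \textbf{Circuit Evaluation} (stage 4). Let $V_i=\{j:v_{ij}=g(j)\}$. Each $j\in V_i$ reports the check of client $i$ to $T$. For each $i$, $T$ takes the least check $(\alpha,\beta)$ reported by more than $\kappa/2$ members of $V_i$. A deposit $(\sigma,\sigma')$ committed for client $i$ by proxy $j$ \emph{passes} if $\alpha\sigma+\sigma'=\beta(j)$. $T$ interpolates the points $(j,\sigma)$ of the first $\kappa/2+1$ passing deposits, and reads the value at $0$ as $(x_i,\rho_i)$. If there is no such check, or too few deposits pass, it uses zeros. $T$ evaluates $f$ and gives $c_i=y_i\oplus\rho_i$ to each proxy that committed a deposit for client $i$.

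\item \textbf{Output.} These proxies send $c_i$ to client $i$. The client takes the value sent by more than $\kappa/2$ members of $U_{i,g(i)}$ and removes the pad.
\end{enumerate}
\end{protocol}

\subsection{Remarks}
Given its share of the protocol description, a party's local work obeys the same bound as its communication, with one exception. In Steps~1 and~2 it must store and inspect up to one short unsolicited message from each corrupted party.

Byzantine agreement needs only the labels of Step~1 and the lottery. The proxies give their bits directly to $T$, which announces the majority together with $g$. This machine has size $\Ot(n)$. With the largest $r$ in Theorem~\ref{thm:ae}, the analysis below gives $\Ot(\sqrt n)$ bits per party and $\polylog(n)$ rounds. These are the bounds of~\cite{KS}, without erasure.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
\subsection{Proof Sketch}
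By Theorem~\ref{thm:ae}, we may treat $T$ as a trusted party. The adversary then corrupts at most $t$ clients and seizes at most $t+o(n)\le n/3$ proxies. We give it the entire state and full control of each seized proxy, which can only help it. Seizing proxy $i$ does not corrupt client $i$.

We compare this execution with a \emph{corrected} one, which differs in four ways.
\begin{itemize}[nosep]
\item The lists of $T$, honest clients and unseized proxies are never cut off.
\item Every honest client adopts the true $g$.
\item $T$ uses the true $(x_i,\rho_i)$ of every client that is honest when stage~4 is evaluated.
\item Every honest client outputs the value $y_i$ computed by $T$.
\end{itemize}
The \emph{committees} of client $i$ are $U_{i1},\dots,U_{iL}$ and $V_i$, where we regard the coins of $T$ as fixed in advance. There are three bad events.
\begin{itemize}[nosep]
\item \emph{Overflow:} a list of $T$, an honest client or an unseized proxy has more than $4\kappa L$ items.
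\item \emph{Capture:} while client $i$ is honest, one of its committees has at least $\kappa/2$ seized members or at most $\kappa/2$ unseized members.
\item \emph{Forgery:} for a client $i$ that is honest in Step~5, some proxy $j$ has committed a deposit other than $(s_{i,g(i)}(j),s'_{i,g(i)}(j))$ that passes the check $(\alpha_i,\beta_i)$.
\end{itemize}
We show that bad events are rare, that the two executions agree until one occurs, and that the corrected execution can be simulated.

\subsection{Security of the Committees}
\begin{lemma}\label{lem:bad}
In the corrected execution, the bad events have negligible probability.
\end{lemma}
\begin{proof}
\emph{Overflow.} The lists of Steps~1 and~2 have binomial length with mean $\kappa L$, so a Chernoff bound applies. The reports of a proxy in Step~6 correspond to part of its list from Step~2. Every other list is no longer than the number of senders $j$ from whom one recipient got the label $g(j)$, or is the reply of $T$ to a list of legal length. All labels are sent before the lottery, so they are independent of $g$. By $\kappa$-wise independence, the number of such senders reaches $4\kappa L$ with probability at most
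\[
\binom n\kappa L^{-\kappa}\Big/\binom{4\kappa L}{\kappa}\le\Big(\frac{n}{3\kappa L^2}\Big)^{\kappa}\le 3^{-\kappa}.
\]

\emph{Capture.} Fix $i$, and fix all coins except the labels $(u_{ij},v_{ij})_{j\in[n]}$. While client $i$ is honest and proxy $j$ is unseized, the pair $(u_{ij},v_{ij})$ has no effect on the view of the environment. Indeed, it affects only the states of client $i$, proxy $j$ and $T$, and the traffic among them. The corrections remove its effect on the other items in their lists, on the function that client $i$ adopts, and on all outputs.

Each newly seized proxy therefore lies in a given committee of $i$ with conditional probability $\kappa/n$. The number of seized members is dominated by a binomial variable with mean at most $\kappa/3$, and the size of the committee is binomial with mean $\kappa$. Except with probability $e^{-\Omega(\kappa)}$, the first is at most $0.4\kappa$ and the second is at least $0.95\kappa$.

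\emph{Forgery.} The deposits are committed before $\alpha_i$ is drawn, and a wrong deposit passes for at most one value of $\alpha_i$. So each passes with probability at most $2^{-\kappa}$.

A union bound over the polynomially many lists, committees and deposits finishes the proof.
\end{proof}

\subsection{Security of Input Commitment and Output}
\begin{lemma}\label{lem:agree}
When run on the same coins, the actual and corrected executions agree until a bad event occurs.
\end{lemma}
\begin{proof}
Without overflow, no list is cut off. Let client $i$ be honest, and suppose that there is no capture or forgery.

In Step~3, the unseized members of $U_{i,g(i)}$ send it $g$, and there are more than $\kappa/2$ of them. Any other function comes only from seized proxies, and no committee has $\kappa/2$ of those. So the client adopts $g$.

The unseized members of $V_i$ sent the client their labels, so they receive its check and report it. By the same count, $T$ takes this check and no other. At least $\kappa/2+1$ correct deposits were committed, and only correct deposits pass. So $T$ recovers $(x_i,\rho_i)$. Finally, the same count for $U_{i,g(i)}$ shows that the client takes $c_i$ in Step~7.
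\end{proof}

\subsection{Security of Protocol~\ref{pro:main}}
\begin{lemma}\label{lem:sim}
The corrected execution, stopped just before a capture, can be simulated perfectly in the ideal process.
\end{lemma}
\begin{proof}
The simulator runs the corrected execution with $s_{ia}(0)=0$ for all honest clients. In Step~6 it computes the pairs $(x_i,\rho_i)$ of the corrupted clients as $T$ would. It submits their inputs, learns their outputs, and computes their $c_i$. For honest clients it draws $c_i$ uniformly.

Suppose that client $i$ is corrupted after it has drawn its polynomials. The simulator learns $x_i$. If $f$ has been evaluated, it also learns $y_i$ and sets $\rho_i=c_i\oplus y_i$. Otherwise it draws $\rho_i$ uniformly. Let $\xi=(x_i,\rho_i)$. For each $a$, fix a polynomial $e_a$ of degree at most $\kappa/2$ that equals $1$ at $0$ and vanishes on the seized members of $U_{ia}$. It exists because there are fewer than $\kappa/2$ of them. The simulator applies the map
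\[
(s_{ia},\,s'_{ia})\ \longmapsto\ (s_{ia}+\xi e_a,\ s'_{ia}-\alpha_i\xi e_a),
\]
with $\alpha_i=0$ if it has not been drawn yet. It updates the deposits held or committed by unseized proxies to match. It then hands over the state of the client.

Fix the labels and the view so far. For each honest client, this map is a bijection from polynomials hiding $0$ to polynomials hiding $\xi$. It preserves $\beta_i$ and the deposits of all seized proxies. So the view has the same probability whatever the polynomials of honest clients hide, and the map produces the correct conditional distribution of the hidden state. The only other place where $\rho_i$ enters the view is $c_i=y_i\oplus\rho_i$, which is therefore uniform.
\end{proof}

Lemmas~\ref{lem:bad}--\ref{lem:sim} show that Protocol~\ref{pro:main} has negligible error.

\subsection{Cost Analysis}
Outside $T$, each party sends a constant number of lists, which is $\Ot(\sqrt n)$ bits.

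The machine $T$ has size $\Ot(m+n^{3/2})$ and depth $\Ot(D)$. In stage~1 it samples, for each proxy, the geometric gaps between the first $4\kappa L$ clients whose labels are not $\bot$, and takes prefix sums. Sampling to $\kappa$ bits of precision, here and at the clients, adds negligible error. Stage~4 handles $\Ot(n^{3/2})$ short records. A constant number of sorts and prefix computations group them by client, select the checks, select the passing deposits, and return each $c_i$ to its proxies. What remains is one small interpolation per client and the circuit for $f$.

Theorem~\ref{thm:ae} with $r=\max\{24,\lceil26/\delta\rceil\}$ now gives the first set of bounds in Theorem~\ref{thm:main}. The choice $r=\lfloor\log n/(3\log\log n)\rfloor$ makes $n^{1/r}$ polylogarithmic and gives the second. \qed

\section{Almost-Everywhere MPC}\label{sec:ae}
This section proves Theorem~\ref{thm:ae}. We first pass to a model with many small processors, of which fewer than $n$ are corrupted. We then compute privately in that model.

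\subsection{Using Quorums as Gates}
A \emph{network} consists of $n$ \emph{terminals}, one for each party, and of \emph{processors}, joined by wires. It runs in steps. A processor is a Boolean circuit that runs in one fixed step. It reads wires written in earlier steps, may toss coins, and writes its outgoing wires. Each wire has one reader. The \emph{size} of a network is its total number of gates and wires. Its \emph{depth} is the sum, over the steps, of the largest depth of a processor in that step.

An adversary may corrupt terminals and processors at any time. It sees their coins and their incident wires, past and future, as soon as these exist. At the end of each step, it may overwrite the wires that corrupted terminals and processors wrote in that step. A value outside the legal range of a wire is read as $0$.

\begin{lemma}\label{lem:quorum}
The parties can emulate a network of size $N\le\poly(n)$ in a number of rounds that is $\polylog(n)$ times its depth. Each party sends $\Ot(1+N/n)$ bits, plus $\polylog(n)$ bits for each bit that its terminal writes. An adversary that corrupts at most $(1/3-\epsilon)n$ parties is simulated perfectly by one that corrupts their terminals and fewer than $n$ processors.
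\end{lemma}
\begin{proof}
\emph{Quorums.} Make all fan-ins and fan-outs at most two. Put an identity gate on each bit that enters a processor. This gate belongs to the reader, but is evaluated at the end of the step in which the bit is written. Let $N'=O(N)$ be the resulting number of gates.

Give each gate an independent random quorum of $h=3h'+1$ parties, where $h=O(\log n)$ satisfies $e^{-2\epsilon^2h}\le1/(4N')$. A gate is \emph{lost} if more than $h'$ of its members are corrupted. For a fixed corrupted set, Hoeffding's inequality shows that each gate is lost with probability at most $1/(4N')$. The probability that some corrupted set makes $n$ gates lost is therefore at most $2^n(N')^n(4N')^{-n}=2^{-n}$. By a Chernoff bound, with high probability every party lies in $O(hN'/n+\log n)$ quorums. Fix an assignment with both properties.

\emph{Emulation.} A bit is represented by the table $(F(i,j))_{i,j\in[h]}$ of a polynomial $F$ of degree at most $h'$ in each variable, over a prime field with $O(h)$ elements and more than $h$ of them. The polynomial is uniform subject to $F(0,0)$ being the bit. Member $i$ of the writing quorum holds row $i$, and sends entry $(i,j)$ to member $j$ of the reading quorum.

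Each quorum runs \alg{CMPC} on the entries that its members received. For each incoming table, the circuit decodes every row, and then decodes the values of the rows at $0$. It uses $0$ if a decoding fails or the result is not a bit. It evaluates the gate and outputs a fresh table for each outgoing wire. A terminal plays all $h$ members on its side of a wire.

If neither end of a wire is lost or a corrupted terminal, the adversary holds at most $h'$ rows and $h'$ columns. These are independent of the bit, and changing them does not change the decoded bit.

\emph{Simulation.} Extend the ideal process of each run of \alg{CMPC} as follows. Once the gate is lost, it reveals all its inputs and outputs so far, and leaves the remaining outputs to the simulator. \alg{CMPC} emulates this process perfectly for any number of corruptions. To see this, run its usual simulator until the gate is lost. At that moment the simulator learns everything that has passed between this run and its environment. It samples the states of the members from their real conditional distribution, and continues with the real protocol.

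Now replace all runs by these ideal processes. The network adversary corrupts a processor when one of its gates is lost. It samples the visible rows and columns of each table as they are needed, which requires no knowledge of the bit. When it corrupts a processor or terminal, it learns the bits on all wires inside or incident to it, and completes their tables conditionally on those bits. From then on it runs that processor itself. For a wire that leaves a corrupted processor or terminal, it knows every entry that the reader decodes. So it knows the decoded bit by the end of the step, and writes that bit on the wire.
\end{proof}

\subsection{Words and Secrets}
Let $k$ be the least power of two such that, with $d=48k$ and $q=128k$,
\begin{equation}\label{eq:k}
k^r\ \ge\ 2^{11r}q^{12}n .
\end{equation}
The bounds on $r$ give $\log^3n\le k=O(n^{2/r})$, and the minimality of $k$ gives $q^r\le2^{O(r)}q^{12}n$.

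Let $\F$ be the field with $q$ elements, and let $0\le j\le r$. A \emph{word} is a function $\F^j\to\F$, carried by one wire per \emph{position} in $\F^j$. Distance is Hamming distance. A \emph{line} is always axis-parallel. A \emph{flat} is a set $\F^l\times\{a\}$ with $a\in\F^{j-l}$, and its \emph{weight} is $k^l$. In particular, a position is a flat of weight $1$. We write $\Pol_e$ for the polynomials in $X_1,\dots,X_j$ of degree less than $e$ in each variable, and we view them as words.

Choose distinct primes $k_1,\dots,k_r$ in $[2k,4k)$. They exist because $k\ge\log^3n$. Let $\mu_l(X_l)$ be irreducible over $\F$ of degree $k_l$. Dividing $W\in\Pol_e$ by $\mu_1,\dots,\mu_j$ in turn gives
\begin{equation}\label{eq:div}
W=\overline W+\sum_l\mu_lW_l,\qquad W_l\in\Pol_e,\qquad \deg_{X_l}\overline W<k_l .
\end{equation}
We call $\overline W$ the \emph{secret} of $W$. The next lemma shows that the secret can be changed without changing the values on any given set of fewer than $k^j$ positions.

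\begin{lemma}\label{lem:thin}
Suppose that $S\subseteq\F^j$ is covered by flats of total weight less than $k^j$. Then some $E\in\Pol_{5k}$ vanishes on $S$ and has $\overline E=1$.
\end{lemma}
\begin{proof}
The space $\Pol_k$ has dimension $k^j$, and vanishing on a flat of weight $k^l$ imposes $k^l$ linear conditions on it. So some nonzero $G\in\Pol_k$ vanishes on $S$. The ring $\F[X_1,\dots,X_j]/(\mu_1,\dots,\mu_j)$ is a tensor product of finite extensions of $\F$ whose degrees are pairwise coprime, so it is a field. Since $\overline G=G\neq0$, the polynomial $G$ has an inverse $G'\in\Pol_{4k}$ in this field. Take $E=GG'$.
\end{proof}

Errors are removed by a \emph{sweep}. For $l=1,\dots,j$ in turn, each line in direction $l$ is given to a new processor. If some polynomial of degree less than $q/2$ is within distance $q/4$ of the line, the processor replaces the line by it. Otherwise it leaves the line unchanged.

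\begin{lemma}\label{lem:sweep}
Suppose that a word is at distance less than $(16k)^j$ from $W\in\Pol_{q/2}$. After a sweep with $\phi$ corrupted processors, it is at distance at most $8^jq\phi$ from $W$.
\end{lemma}
\begin{proof}
Let $O_0$ be the set of initial errors, and let $N_0=\emptyset$. Let $O_l$ be the set of $y\in\F^{j-l}$ such that $(c,y)\in O_{l-1}$ for more than $q/8=16k$ values of $c$. Let $N_l$ be the union of the lines in direction $l$ that have a corrupted processor or contain more than $q/8$ points of $N_{l-1}$.

After direction $l$, all errors lie in $(\F^l\times O_l)\cup N_l$. Indeed, by induction, any line in direction $l$ outside this set has an honest processor and at most $q/4$ errors. We have $|O_l|\le|O_{l-1}|/(16k)$, so $O_j$ is empty. If $\phi_l$ processors of direction $l$ are corrupted, then $|N_l|\le8|N_{l-1}|+q\phi_l$. Hence $|N_j|\le8^jq\phi$.
\end{proof}

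Words are created by a network \alg{Encode}. Fix $A\subseteq\F$ with $|A|=d$. \alg{Encode} has a \emph{leaf} processor at each position of $A^r$, and each leaf holds one value for each of $b$ words. A value is a constant, is drawn by the leaf, or comes from a terminal. Let $W_1,\dots,W_b\in\Pol_d$ interpolate the values that the leaves would hold if nobody deviated.

\begin{theorem}\label{thm:encode}
There is such a network \alg{Encode} of size $\Ot((b+q)q^r)$ and depth $\Ot(q^2)$, and an algorithm called the \emph{tracker}, with the following properties. The tracker is told the amounts by which corrupted terminals change their values. It \emph{marks} positions, and it accesses $W_1,\dots,W_b$ only by querying them at marked positions. For any $W_1,\dots,W_b$ and any adversary that corrupts fewer than $n$ processors, it fails with negligible probability. Until it fails:
\begin{enumerate}[nosep]
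\item It reproduces the view of the adversary exactly, also for corruptions made after \alg{Encode} ends. It marks at most $k^r/q^4$ positions.
\item When \alg{Encode} ends, it knows $\Delta_1,\dots,\Delta_b\in\Pol_d$ such that the $i$-th output word is within distance $8^rqn$ of $W_i+\Delta_i$. It also knows the difference between these two words.
\item $\Delta_i$ vanishes at each unmarked leaf, unless that value came from a corrupted terminal.
\end{enumerate}
\end{theorem}

We prove this in Section~\ref{sec:encode}. For the rest of the present section, all words have $j=r$.

\subsection{Circuit Evaluation}
We use two kinds of operations on words, and we sweep every word that they produce.
\begin{itemize}[nosep]
\item A \emph{point operation} has one processor per position. It copies a word, multiplies two words, or forms a linear combination of at most $r+1$ words with public coefficients that may depend on the position.
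\item A \emph{line operation} has one processor for each line in some direction $l$. The processor interpolates its line by a polynomial $p$ of degree less than $q$, applies a fixed linear map to $p$, and writes the values of the result.
\end{itemize}
For the maps used below, an operation and its sweeps have size $\Ot(q^r)$ and depth $\Ot(q)$.

A \emph{random word} is an output of \alg{Encode} whose leaf values are drawn uniformly. To \emph{refresh} $W\in\Pol_{40k}$, take unused random words $H_1,\dots,H_r$ and form
\[
W+\sum_l\mu_lH_l\ \in\ \Pol_{52k}\subseteq\Pol_{q/2}.
\]
Then apply the line operation $p\mapsto p\bmod\mu_l^5$ in each direction $l$. The result lies in $\Pol_{20k}$ and has the same secret as $W$.

Choose $A$ to contain an additive subgroup $A_0$ of size $k$, and let $\nu(X)=\prod_{a\in A_0}(X-a)$. The $k^r$ positions in $A_0^r$ are the \emph{slots}. A \emph{register} is a word in $\Pol_{20k}$ whose secret lies in $\Pol_k$. Its \emph{content} is the list of values of the secret at the slots. The content determines the secret. Registers support the following instructions.
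\begin{itemize}[nosep]
\item \emph{Constant.} Use the polynomial in $\Pol_k$ with the given content, built into the processors that read it.
\item \emph{Add.} Add the two words and refresh.
\item \emph{Multiply.} Multiply the two words and refresh. Then, for each $l$, apply $p\mapsto(p\bmod\mu_l)\bmod\nu$ in direction $l$ and refresh.
\item \emph{Translate by $a\in A_0$ in direction $l$.} Apply $p\mapsto(p\bmod\mu_l)(X+a)$ in direction $l$ and refresh.
\end{itemize}
A line operation in direction $l$ commutes with reduction in the other variables. So the two maps above act on the secret by reducing it modulo $\nu(X_l)$ and by translating it, respectively. The product of two secrets in $\Pol_k$ lies in $\Pol_{2k}$, so it is already reduced and is the secret of the product. Thus \emph{Multiply} returns a register whose content is the slotwise product.

\begin{lemma}\label{lem:compile}
A circuit over $\F$ with $M'\le\poly(n)$ gates and depth $D'$, whose inputs and outputs are packed in registers, can be evaluated by $\Ot(M'/k^r+D')$ instructions in $\Ot(D')$ layers.
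\end{lemma}
\begin{proof}
A fixed rearrangement of $s$ packed values takes $\Ot(s/k^r+1)$ instructions in $O(\log n)$ layers. To see this, number the slots using an $\F_2$-basis of $A_0$, and route the values through a Bene\v{s} network. Each of its layers swaps some pairs of values whose indices differ in one given bit. The two values of a pair are either in the same slot of two registers, or are aligned by one translation. Multiplications by constant $0/1$ registers select the pairs to swap, and clear unused slots.

Make the fan-out of the circuit at most two, which costs a factor $O(\log n)$ in depth, and group the gates into layers. Given the packed values of the wires entering an interval of layers, we compute those of the wires leaving it. For one layer, align the operands and apply the gates slotwise. For a longer interval, separate out the wires entering its first half and recurse. Then gather the wires entering its second half, recurse, and pack the outgoing wires.

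An interval with $s$ gates touches $O(s)$ wires, so it needs $\Ot(s/k^r+1)$ instructions outside its recursive calls. There are $\Ot(D')$ intervals, and each gate lies in $O(\log n)$ of them.
\end{proof}

\subsection{Inputs and Outputs}
\begin{lemma}\label{lem:reduce}
It suffices to prove Theorem~\ref{thm:ae} for deterministic machines, with a simulator that is shown the outputs of all parties as soon as a stage is evaluated.
\end{lemma}
\begin{proof}
Let each party include a fresh uniform pad in its input, and let the machine add this pad to the party's output. The padded output of an unseized party is uniform, so a simulator can draw it. If the party is seized later, the simulator defines the pad as the difference between that string and the true output.

To supply coins, let each party also contribute a uniform element of a binary field with between $2n$ and $4n$ elements. The machine interpolates the contributions by a polynomial of degree less than $n$, and uses its values at $\lfloor n/2\rfloor$ further points as coins. These values and any $\lceil n/2\rceil$ contributions are uniform and independent. Fewer than $n/2$ parties are ever seized, so the simulator can answer each seizure with a fresh uniform contribution. Replacing contributions only adds to the coins a vector that is independent of them. We use $O(M/n)$ copies of this construction.

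The new machine has size $\Ot(M)$ and depth $\Ot(D)$.
\end{proof}

Before an input is first refreshed, corrupted processors see linear combinations of the data of many terminals. We use Toeplitz hashing to confine this leakage to a few of them.

\begin{lemma}\label{lem:hash}
Let $\mathcal L$ be a set of $N$ linear forms over $\F_2$ in $(w_j,z_j)_{j\in[n]}$, where $w_j,z_j\in\F_2^\ell$, and let $s\geq1$. There are $\ell\times\ell$ Toeplitz matrices $R_1,\dots,R_n$ with the following property. Let the $z_j$ be uniform and independent, and let $w_j=x_j+R_jz_j$. For every $B\subseteq[n]$ and every $Q\subseteq\mathcal L$ with $|Q|\le s$, the joint distribution of $(z_j)_{j\in B}$ and the forms in $Q$ depends on $x_j$ for fewer than $2u$ indices $j\notin B$, where $u=\lceil(2n+s\log(N+1))/\ell\rceil$.
\end{lemma}
\begin{proof}
A sum of forms can be written as
\[
\sum_j\langle a_j,w_j\rangle+\langle a'_j,z_j\rangle=\sum_j\langle a_j,x_j\rangle+\langle R_j^{\top}a_j+a'_j,z_j\rangle .
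\]
Its \emph{support} is $\{j\notin B:a_j\neq0\}$. Call it \emph{unmasked} if $R_j^\top a_j=a'_j$ for all $j\notin B$.

Choose the $R_j$ uniformly and independently. If $a_j\ne0$, then $R_j^\top a_j$ is uniform. So a sum whose support has size at least $u$ is unmasked with probability at most $2^{-u\ell}$. There are $2^n$ sets $B$ and at most $(N+1)^s$ sums of at most $s$ forms. Hence, except with probability $2^{-n}$, every unmasked sum of at most $s$ forms has support of size less than $u$.

Fix such matrices, and fix $B$ and $Q$. The unmasked sums of forms in $Q$ are a vector space. Let $Y$ be the union of their supports. A random element of this space has each $j\in Y$ in its support with probability at least $1/2$, so $|Y|<2u$. Given $x$ and $(z_j)_{j\in B}$, the values of the forms in $Q$ are uniform on the affine space cut out by the values of the unmasked sums. Those values involve $x_j$ only for $j\in B\cup Y$.
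\end{proof}

Pad all inputs and outputs to $\ell=\lceil(M+k^r)/n\rceil$ bits. Let $C$ be the code of~\cite{SpiLT} for messages of $2\ell$ bits. It has length $O(\ell)$ and corrects $\gamma\ell$ errors, for a constant $\gamma>0$. We lay out $n$ codewords, one per terminal, in the slots of $I=O(n\ell/k^r)$ words. The matrices $R_j$ are fixed in Section~\ref{sec:aeproof}.

\begin{protocol}[One stage of a deterministic machine]\label{pro:stage}\leavevmode
\begin{enumerate}
\item \textbf{Encoding.} Terminal $j$, with input $x_j$, draws $z_j\in\F_2^\ell$ uniformly. It sends the bits of $C(x_j+R_jz_j,\,z_j)$ to its slots in the $I$ \emph{input words}. All other leaves of these words hold $0$. Run \alg{Encode} on the input words and on all random words needed in this stage.
\item \textbf{Loading.} Apply $p\mapsto p\bmod\nu$ to each input word in each direction. This gives a word in $\Pol_k$ with the same values at the slots. Refresh it to get a register.
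\item \textbf{Evaluation.} Use Lemma~\ref{lem:compile} to evaluate the following circuit. It maps each symbol $\sigma$ to the bit $\sigma^{q-1}$, decodes each codeword to a pair $(w_j,z_j)$, and runs the stage on the inputs $w_j-R_jz_j$. It puts $C(y_j,0)$ for each output $y_j$ into $I$ \emph{output registers}, whose other slots hold $0$. The state of the machine stays in registers.
\item \textbf{Opening.} Apply $p\mapsto p\bmod\mu_l$ to each output register in each direction $l$. This replaces the word by its secret. Send the symbol in each slot to its terminal, which decodes its codeword.
\end{enumerate}
\end{protocol}

\subsection{Proof of Theorem~\ref{thm:ae}}\label{sec:aeproof}
By Lemmas~\ref{lem:quorum} and~\ref{lem:reduce}, it suffices to simulate an adversary that attacks the network of Protocol~\ref{pro:stage} and corrupts fewer than $n$ processors. We stop if the tracker of some stage fails, which has negligible probability.

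The \emph{nominal words} are the polynomials $W_i$ and $W_i+\Delta_i$ of Theorem~\ref{thm:encode}, together with the polynomials that a fault-free run of Steps~2--4 computes from the words $W_i+\Delta_i$ of the current and earlier stages. For this purpose, a terminal that is corrupted before a stage begins has input $0$ and a uniform $z_j$. The \emph{offset} of a wire in Steps~2--4 is its actual value minus its nominal value.

\begin{lemma}\label{lem:track}
The trackers extend to one tracker for the whole network. It maintains a growing set $S$ of at most $k^r/q^3$ marked positions, and a growing set $B$ consisting of the corrupted terminals and $o(n)$ others.
\begin{enumerate}[nosep]
\item It reproduces the view of the adversary and the outputs of the terminals. It uses only the values of nominal words on $S$, the pairs $(x_j,z_j)$ for $j\in B$, and the outputs of the stages whose \alg{Encode} has ended.
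\item When the \alg{Encode} of a stage ends, it knows substitute inputs for the terminals then in $B$. The stage is evaluated on these and on the true inputs of all other terminals.
\item Every terminal outside $B$ obtains its correct output.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction, every swept word is within distance $8^rqn$ of its nominal word. Indeed, the result of an operation on such words has at most $q\cdot8^rqn+qn<(16k)^r$ errors, by~\eqref{eq:k}. So Lemma~\ref{lem:sweep} applies.

Let $S$ contain the positions marked in any run of \alg{Encode}, the positions handled by corrupted processors of Steps~2--4, and the positions of all errors left by the sweeps of these steps. Different sweeps have different processors, so by Lemma~\ref{lem:sweep} there are at most $8^rqn$ positions of the last kind in total. Thus $|S|\le O(k^r/q^4)+qn+8^rqn\le k^r/q^3$.

The tracker computes all offsets. An honest linear processor applies its linear map to the offsets. An honest sweep processor applies its own rule to the offsets, because that rule commutes with adding a polynomial of degree less than $q/2$. An honest multiplication has offset zero unless one of its operands has an error. In that case the position is marked, and the tracker queries the nominal operands. For a corrupted processor, it queries the nominal values of the incident wires. It can then show their actual values, and find the offsets of whatever the adversary writes.

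Put a terminal in $B$ if it is corrupted or if more than $\gamma\ell$ symbols of its codeword lie at marked positions. At most $I|S|/(\gamma\ell)=O(n/q^3)$ terminals are of the second kind. For $j\notin B$, part~3 of Theorem~\ref{thm:encode} shows that Step~3 recovers $x_j$. Likewise, such a terminal receives at most $\gamma\ell$ wrong symbols in Step~4. For $j\in B$, the tracker computes the decoded input from $(x_j,z_j)$ and the $\Delta_i$. It computes the symbols received by any terminal from the outputs of the stage and the offsets.
\end{proof}

Consider the nominal input words, and the words derived from them in Step~2 before the refresh. Apart from constants that come from the $\Delta_i$, each bit of each of their values is a linear form in $(x_j+R_jz_j,\,z_j)_{j\in[n]}$. These $\poly(n)$ forms do not depend on the $R_j$, and they are the same in every stage. We take the $R_j$ from Lemma~\ref{lem:hash}, applied to these forms with $s=\lceil(r+1)I(k^r/q^3)\log q\rceil$.

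Let $Q$ be the set of forms at positions in $S$. Let $Y$ be the set of $j\notin B$ such that the distribution in Lemma~\ref{lem:hash} depends on $x_j$. Since $\ell\geq k^r/n\ge q$, we have
\[
|Y|=O\big(1+n/\ell+n\log^3n/q^3\big)=o(n).
\]
As $B$ and $S$ grow, so does $B\cup Y$, because the earlier distribution is a marginal of the later one.

At a given moment, call a list of inputs for the stages begun so far \emph{consistent} if two conditions hold. It agrees with the true inputs on $B\cup Y$. After the substitutions made so far, it yields the true outputs in every stage whose \alg{Encode} has ended.

\begin{lemma}\label{lem:privacy}
Fix the history of the tracker up to some moment, and hence $S$, $B$, the $\Delta_i$ and the substitutions. Fix values for $(z_j)_{j\in B}$ and for the nominal words on $S$ that extend the answers given to the tracker so far. The probability of these values, over the $z_j$ and the leaves of the random words, is the same for all consistent inputs.
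\end{lemma}
\begin{proof}
Let $x$ and $\tilde x$ be consistent. We give a bijection on the coins which, together with the change from $x$ to $\tilde x$, preserves the fixed values.

By the definition of $Y$, in each stage there is a permutation of the possible vectors $(z_1,\dots,z_n)$ that preserves $(z_j)_{j\in B}$ and the forms in $Q$. Apply it. Then each word of Step~2 before the refresh changes by a polynomial that vanishes on $S$.

Let $S^+$ be the union of all lines that meet $S$. Then $|S^+|\le rq|S|<k^r$. By Lemma~\ref{lem:thin}, some $E\in\Pol_{5k}$ vanishes on $S^+$ and has $\overline E=1$. By~\eqref{eq:div}, we can write $1-E=\sum_l\mu_lE_l$ with $E_l\in\Pol_{5k}$.

We go through the refreshes in order. Suppose that the word entering a refresh changes by $\Gamma\in\Pol_{40k}$, where $\Gamma$ vanishes on $S$. The polynomial $Z=E\overline\Gamma-\Gamma\in\Pol_{40k}$ vanishes on $S$ and has secret $0$. So $Z=\sum_l\mu_lZ_l$ with $Z_l\in\Pol_{40k}$. Add
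\[
EZ_l+E_lZ\ \in\ \Pol_{45k}\subseteq\Pol_d
\]
to the random word $H_l$ of this refresh. This polynomial vanishes on $S$, and
\[
\Gamma+\sum_l\mu_l(EZ_l+E_lZ)=\Gamma+EZ+(1-E)Z=E\overline\Gamma .
\]
Reduction modulo $\mu_l^5$ fixes $E\overline\Gamma\in\Pol_{9k}$. So every word computed in the refresh changes by $E\overline\Gamma$, which vanishes on $S^+$.

Each refresh in Step~3 is applied to the result of one point or line operation on constants and copies of refreshed words. The value of that result at a position of $S$ depends only on the operands on $S^+$. So its change vanishes on $S$, and the induction continues.

Finally, the substitute inputs are determined by the fixed values, so $x$ and $\tilde x$ give the output registers the same secrets. For these registers $\overline\Gamma=0$. They do not change at all, and neither do the words of Step~4.

Each random word was translated by an amount that depends only on the $z_j$ and on earlier random words. The map on coins is therefore a bijection. It sends the coins that give the fixed values under $x$ to coins that give them under $\tilde x$. Exchanging $x$ and $\tilde x$ shows that the two probabilities are equal.
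\end{proof}

\paragraph{The simulator.}
The simulator runs the tracker. Before each query and each evaluation, it seizes the current set $B\cup Y$, which has at most $t+o(n)$ members. It answers a query for $x_j$ with the input it has learned. For any other query it picks a consistent list of inputs, and samples the answer from its distribution under those inputs, conditioned on all earlier answers. When the \alg{Encode} of a stage ends, it submits the substitute inputs and learns the outputs. It gives the seized terminals the outputs that the tracker computes.

To check this, fix the coins of the environment, the adversary and the tracker. A sequence of answers then determines the whole history, including the inputs $x$ that the environment has chosen. In the real network, this sequence occurs exactly when the $z_j$ and the nominal words take the listed values under $x$. So the next real answer has its distribution under $x$, conditioned on the earlier answers. By Lemma~\ref{lem:privacy}, this is the distribution that the simulator uses. By Lemma~\ref{lem:track}, the outputs of unseized parties also agree. The simulation is thus perfect until a tracker fails.

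\paragraph{Costs.}
The circuit of Step~3 has size $\Ot(M+k^r)$ and depth $\Ot(D)$. By Lemma~\ref{lem:compile}, a stage needs $\Ot(M/k^r+D)$ operations and random words. With Theorem~\ref{thm:encode}, the network has size
\[
\Ot\big((M/k^r+D+q)\,q^r\big)\le 2^{O(r)}\,\Ot(M+Dq^{13}n)
\]
and depth $\Ot(Dq+q^2)$. Each terminal writes $O(\ell)$ bits. Since $q=O(n^{2/r})$, Lemma~\ref{lem:quorum} gives the stated bounds. \qed

\section{Robust Encoding}\label{sec:encode}
This section proves Theorem~\ref{thm:encode}. The natural way to encode is to interpolate in one direction after another. But the adversary can afford to ruin a small partial encoding, and interpolation would spread the damage over the entire word. We therefore test partial encodings before merging them. The positions must then agree on which ones to discard, and for this they need coins.

\subsection{The Encoding Tree}
A \emph{node} at level $i$, for $0\le i\le r$, is an element $a\in A^{r-i}$. Its flat is $\F^i\times\{a\}$. For $i\geq1$, its children are the $d$ nodes $(c,a)$ with $c\in A$. Level $0$ consists of the leaves, and level $r$ is the root.

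Besides their values for the $b$ words, the leaves draw uniform values for $r\kappa$ \emph{coin words}. We reserve $\kappa$ of these for each of the levels $1,\dots,r$. A node at level $i$ outputs a \emph{block} for each of the $b$ words, and for each coin word reserved for a level above $i$. A block is a word on the flat of the node. The blocks of a leaf are its values, and the blocks of the root are the output of \alg{Encode}.

To \emph{average} numbers in $[0,1]$ held at the positions of $\F^j$, go through the $j$ directions, and let one processor per line replace the numbers on that line by their mean. Each position ends with an \emph{estimate} of the overall mean. We only average bits, so $O(\log n)$ bits of precision make the arithmetic exact.

\begin{protocol}[A node at level $j+1$]\label{pro:node}
Identify the flat of each child with $\F^j$, and let $\Theta=k^j/q^3$. Set aside the $d\kappa$ \emph{coin blocks} of the children that are reserved for this level. Each action of a position below is done by a new processor for each child.
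\begin{enumerate}
\item \textbf{Test.} Each position copies its symbols of the remaining blocks. For every such block and every line, a processor checks whether the block has degree less than $d$ on that line. A position \emph{flags} a child if a line through it fails for some block of that child.
\item \textbf{First Vote.} For each child, average the flags. A position votes $1$ if its estimate is less than $2\Theta/q^j$, and $0$ otherwise.
\item \textbf{Agreement.} Run one phase for each coin block, one after another.
\begin{enumerate}[nosep]
\item For each child, average the votes.
\item Then open the coin block. For $l=1,\dots,j$, apply in direction $l$ the line operation that replaces $p$ by the constant coefficient of $p\bmod\mu_l$, and sweep.
\item Each position turns its symbol of the result into a threshold, by a fixed balanced map $\F\to\{1/3,2/3\}$. Its new vote on a child is $1$ if its estimate exceeds the threshold, and $0$ otherwise.
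\end{enumerate}
\item \textbf{Filter.} For each child, average the votes once more. A position whose estimate is less than $1/2$ replaces all its symbols from that child by $0$.
\item \textbf{Merge.} For each remaining word and each $y\in\F^j$, a processor interpolates the $d$ symbols of the children at $y$ by a polynomial of degree less than $d$. It writes the values along the line in direction $j+1$. Sweep each resulting block.
\end{enumerate}
\end{protocol}

\subsection{Proof of Theorem~\ref{thm:encode}}
\subsubsection{Preliminaries}
We need a simple axis-parallel low-degree test.

\begin{lemma}\label{lem:test}
Suppose that a word on $\F^j$ has degree less than $d$ on all but $\lambda$ lines, where $\lambda<(2k)^j/q^2$. Then it is within distance $8^jq\lambda$ of $\Pol_d$.
\end{lemma}
\begin{proof}
We use induction on $j$. The case $j=0$ is trivial. Cut $\F^j$ into $q$ slices according to the last coordinate. At least $q/2\geq d$ slices contain at most $2\lambda/q<(2k)^{j-1}/q^2$ failing lines each. Choose $d$ of them. By induction they agree with polynomials in $\Pol_d$, apart from at most $8^{j-1}q\lambda$ errors in total. Let $W\in\Pol_d$ interpolate these $d$ polynomials.

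The word agrees with $W$ on every line in direction $j$ that does not fail and avoids those errors. Its distance from $W$ is therefore at most $q(\lambda+8^{j-1}q\lambda)\le8^jq^2\lambda<(16k)^j$. Now imagine a sweep in which the processors of the $\lambda$ failing lines are corrupted and copy their input. This sweep leaves the word unchanged, so Lemma~\ref{lem:sweep} gives the bound.
\end{proof}

Let $\phi(a)$ be the current number of corrupted processors that belong to node $a$ or to its descendants. A node at level $i$ is \emph{good} while
\[
\phi(a)<\theta_i=(k/8)^i/q^8,
\]
and \emph{bad} afterwards. A good leaf is uncorrupted. The root is always good, by~\eqref{eq:k}. For a good node at level $j+1$, with $\phi=\phi(a)$, we have
\begin{equation}\label{eq:good}
8^jq^4\phi<\Theta .
\end{equation}

The votes on a child are \emph{settled} if the fraction of ones is at least $5/6$ or at most $1/6$. At the end of Step~3, the child is \emph{accepted} in the first case and \emph{rejected} in the second. A node \emph{fails} if at that moment it is good and the votes on one of its children are not settled.

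\begin{lemma}\label{lem:average}
In a good node, each averaging leaves at most $q\phi/\eta$ positions whose estimate is off by $\eta$ or more. Settled votes stay settled on the same value through every phase.
\end{lemma}
\begin{proof}
Compare the averaging with a fault-free one on the same bits. An honest processor does not increase the $\ell_1$ distance between the two runs, and a corrupted one increases it by at most $q$. This proves the first claim. If the votes are settled, an honest position whose error is less than $1/6$ votes with the majority under either threshold. By~\eqref{eq:good}, there are at most $6q\phi+\phi\le q^j/6$ other positions.
\end{proof}

\subsubsection{Protocol Analysis}
\begin{lemma}\label{lem:node}
Suppose that no node has failed. Let $a$ be a good node at level $i$ that has finished.
\begin{enumerate}[nosep]
\item Each block of $a$ is within distance $8^iq\phi'$ of a polynomial in $\Pol_d$, where $\phi'$ is the number of corrupted processors in the last sweep of that block.
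\item On the flat of a good child, this polynomial equals the polynomial of the child.
\item Step~4 applies the replacement by $0$ to at most $4q\phi(a)$ positions of each good child.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $i$. The claims are trivial for leaves, so let $i=j+1$. Fix a child. Call a line \emph{spoiled} if, in Step~1, one of its testers or a processor at one of its positions is corrupted. There are at most $r\phi$ spoiled lines. Let $\zeta$ be the number of positions that flag the child.

By Lemma~\ref{lem:average} and~\eqref{eq:good}, at most $q^{j-3}$ estimates in Step~2 are off by $\Theta/q^j$ or more. At most $\phi\le q^{j-7}$ voters are corrupted. Hence the first votes are settled on $1$ if $\zeta\le\Theta$, and on $0$ if $\zeta\ge3\Theta$. They then remain so.

If the child is good, its blocks have at most $8^jq\phi$ errors in total. Every flag lies on a spoiled line or on a line through an error. So $\zeta\le q(r\phi+r8^jq\phi)\le\Theta$, and the child is accepted.

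If any child is accepted, then $\zeta<3\Theta$. Consider one of its blocks. An unspoiled line on which the block has degree at least $d$ is flagged at all $q$ of its positions, and each position lies on at most $r$ lines. So the block has degree less than $d$ on all but $r\phi+r\zeta/q<\Theta$ lines. By Lemma~\ref{lem:test}, it is within distance $8^jq\Theta$ of $\Pol_d$.

Since $a$ did not fail, every child is accepted or rejected. By Lemma~\ref{lem:average} with $\eta=1/3$, all but $4q\phi$ positions follow this verdict in Step~4. This proves the third claim. After Step~4, each block of each child is within distance $8^jq\Theta+4q\phi$ of a polynomial in $\Pol_d$. For a rejected child we take the zero polynomial, and for a good child we take its own.

For each word, let $W\in\Pol_d$ interpolate these $d$ polynomials. Step~5 writes $W$ correctly on all but $d(8^jq\Theta+4q\phi)+\phi\le8^jq^2\Theta$ lines. So there are at most $8^jq^3\Theta=(8k)^j<(16k)^{j+1}$ errors, and Lemma~\ref{lem:sweep} gives the first two claims.
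\end{proof}

The polynomial in this lemma is unique, since distinct members of $\Pol_d$ differ in at least $(q-d)^i$ positions.

\paragraph{The tracker.}
The tracker draws the leaf values of the coin words itself, but consults their polynomials only through queries, as it does for $W_1,\dots,W_b$. Here the nominal value of a wire that carries a word $W$ at position $y\in\F^r$ is $W(y)$. The tracker maintains the offsets of all such wires, and the actual values of all test results, flags, votes and estimates.

Honest copying, merging, sweeping and testing can be done on offsets alone, because nominal words have degree less than $d$ on every line. The tracker makes a query in only three cases.
\begin{itemize}[nosep]
\item It queries the nominal value of a wire incident to a corrupted processor. This includes the coins of a corrupted leaf.
\item It queries the nominal value of a symbol that an honest processor replaces by $0$ in Step~4.
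\item It queries an entire coin block when the opening of that block begins.
\end{itemize}
It marks the positions involved in the first two cases, and the flats of all bad nodes. It fails when a node fails. Until then it reproduces the view of the adversary exactly. For each block of a good node, it finds the difference between the polynomial of Lemma~\ref{lem:node} and the nominal one by decoding the offsets.

Consider a subtree with $\phi$ corrupted processors. They handle at most $q\phi$ positions. A replacement by $0$ lies in the flat of a bad node, unless a good node applies it to a good child. Nodes of the same level have disjoint subtrees, so by Lemma~\ref{lem:node} there are at most $4rdq\phi$ replacements of that last kind. Thus, outside the flats of its bad nodes, the subtree causes queries of the first two kinds at no more than
\begin{equation}\label{eq:scatter}
q\phi+4rdq\phi\le q^3\phi
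\end{equation}
positions.

\begin{lemma}\label{lem:fail}
The probability that some node fails is negligible.
\end{lemma}
\begin{proof}
Consider a failing node $a$ of lowest level, say level $j+1$. It is good at the end of Step~3. Since $\theta_{j+1}<d\theta_j$, one of its children is also good at that time. Fix $a$ and two of its children $c$ and $c'$, possibly equal. There are $\poly(n)$ such triples. It suffices to bound by $2^{-\kappa}$ the probability that no lower node fails, $a$ and $c$ stay good, and the votes on $c'$ end unsettled.

Consider a phase that uses a coin block of $c$. Condition on the history just before the opening, and suppose that $a$ and $c$ are still good. The fraction $\pi$ of ones among the votes on $c'$ is already fixed. The nominal coin block is uniform in $\Pol_d$ and independent of all other nominal blocks at its level. Given the history, it is uniform subject to the values queried so far.

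Only the processors of $a$ and of the subtree of $c$ handle this block. So these queries lie in the flats of bad descendants of $c$, and at no more than $q^3\phi(a)<k^j/2$ further positions, by~\eqref{eq:scatter} and~\eqref{eq:good}. The node $c$ has fewer than $\theta_j/\theta_l=(k/8)^{j-l}$ bad descendants at level $l$. Their flats have total weight at most
\[
\sum_{l<j}(k/8)^{j-l}k^l\le k^j/7 .
\]
By Lemma~\ref{lem:thin}, some $E\in\Pol_d$ with $\overline E=1$ vanishes at all queried positions. Adding a scalar multiple of $E$ to the nominal block preserves the history, and adds that scalar to the secret. The polynomial of $c$ differs from the nominal block by an amount fixed by the history. So the constant coefficient $\chi$ of its secret is uniform in $\F$.

At least one of the two thresholds is at distance at least $1/6$ from $\pi$. With conditional probability at least $1/2$, the value $\chi$ selects such a threshold. Suppose that it does, and that $a$ and $c$ stay good. Each line operation of the opening leaves at most $8^jq^2\phi+q\phi<(16k)^j$ errors, and each sweep reduces them to $8^jq\phi$. So all but $8^jq\phi$ positions obtain $\chi$. By Lemma~\ref{lem:average}, all but $8^jq\phi+7q\phi\le q^j/6$ positions then cast the same vote on $c'$. The votes are settled, and they stay settled.

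The child $c$ supplies $\kappa$ coin blocks, which gives the bound $2^{-\kappa}$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:encode}. Level $l$ has at most $n/\theta_l$ bad nodes, and $8q/k=2^{10}$. By~\eqref{eq:scatter} and~\eqref{eq:k}, the number of marked positions is at most
\[
q^3n+\sum_{l<r}\frac{n}{\theta_l}\,q^l=q^3n+q^8n\sum_{l<r}2^{10l}\le2^{10r}q^8n\le k^r/q^4 .
\]
Part~2 is Lemma~\ref{lem:node} at the root. An unmarked leaf is good, and so are all its ancestors. By Lemma~\ref{lem:node}, the polynomials of the root take there the values that the leaf held. This is part~3.

At each level, the tests, merges and sweeps have size $\Ot(q^r)$ per word. Each of the $d\kappa$ phases has size $\Ot(q^r)$, summed over the nodes of the level, and depth $\Ot(q)$. The total size is $\Ot((b+q)q^r)$, and the depth is $\Ot(q^2)$. \qed

\section{Conclusion}\label{sec:end}
We have shown that $n$ parties can evaluate any circuit with $m$ gates and depth at most $n^{1/2-\delta}$ while sending $\Ot(m/n+\sqrt n)$ bits each, against an adaptive, malicious and unbounded adversary that corrupts a $1/3-\epsilon$ fraction of them. The protocol needs neither setup nor erasure. For these circuits and synchronous networks, this answers the upper-bound side of the question of Dani et al.\ with their own static bound.

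Several questions remain. For deeper circuits our cost has the extra term $Dn^\delta$, which the static protocol avoids. Is some dependence on depth necessary? Can the overhead in communication and the overhead in rounds be polylogarithmic at the same time? Our simulators are unbounded. Can they be made efficient, so that the protocol can be used inside computationally secure ones? Finally, our constants are very large. Is there a version of the protocol that is useful at realistic network sizes?

\end{document}
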